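\documentclass[12pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\dbar}{\overline\partial}
\newcommand{\pa}{\partial}
\newcommand{\ve}{\varepsilon}
\newcommand{\var}{\varphi}
\newcommand{\Om}{\Omega}
\newcommand{\id}{\mathrm{id}}
\newcommand{\IM}{\operatorname{Im}}
\newcommand{\RE}{\operatorname{Re}}

\title[]{Weighted estimates for homotopy operators and local embedding of CR hypersurfaces with two Levi eigenvalues of each sign}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a smooth abstract CR manifold of hypersurface type embeds in $\C^n$ near every point where its Levi form has at least two positive and two negative eigenvalues. Earlier results required three eigenvalues of each sign, and one is not enough. It follows that in real dimension at least seven, Levi signature $(n_+,n_-)$ forces local embeddability precisely when $\min(n_+,n_-)\neq1$. The main tool is an exponentially weighted estimate for a homotopy operator on a thin collar of a quadric. It does not require solvability for $(0,2)$ forms.
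\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper solves the local embedding problem for CR hypersurfaces whose Levi form has at least two eigenvalues of each sign. A \emph{CR manifold of hypersurface type} is a $C^\infty$ manifold $M$ of dimension $2n-1$ with a smooth involutive subbundle $T^{0,1}M\subset\C TM$ of rank $n-1$ such that $T^{0,1}M\cap\overline{T^{0,1}M}=0$. Its \emph{Levi form} is the Hermitian form $i\vartheta([L,\overline{L'}])$ on $T^{0,1}M$, where $\vartheta$ is a nonvanishing real $1$-form annihilating $T^{0,1}M$. We call $M$ \emph{locally embeddable} at a point if some neighborhood of that point has a $C^\infty$ embedding $f$ into $\C^n$ with
\begin{equation}\label{cr}
 Lf=0\qquad\text{for all } L\in T^{0,1}M .
\end{equation}

We first recall what is known. Nirenberg \cite{Ni} showed that local embeddability can fail in dimension three. For definite Levi forms it was proved by Kuranishi \cite{Ku} in dimension at least nine and by Akahori \cite{Ak} in dimension seven. For indefinite Levi forms, Jacobowitz and Treves \cite{JT} found non-embeddable structures of signature $(1,n-2)$. Catlin \cite{Ca} proved embeddability when there are at least three eigenvalues of each sign. To our knowledge the signatures $(2,n-3)$, $n\ge5$, have been open since then. Brinkschulte and Hill \cite{BH} treated compactly supported deformations of $2$-pseudoconcave quadrics.

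Homotopy formulas $\var=\dbar H_1\var+H_2\dbar\var$ are a standard tool for nonlinear problems of this kind. Webster used them to reprove the theorems of Newlander--Nirenberg and Kuranishi--Akahori \cite{W1,W2}; see also \cite{GW}. Gong \cite{Go} constructed such a formula on strictly pseudoconvex domains with $C^2$ boundary. Shi \cite{Sh} estimated Gong's operators in weighted Sobolev spaces, and Shi and Yao \cite{SY} obtained the sharp gain of half a derivative. Formulas of this type lead to Newlander--Nirenberg theorems with boundary, in the strictly pseudoconvex case \cite{GG} and for three negative Levi eigenvalues \cite{GS}. The number three has a definite source. The operator $H_2$ comes from solving the equation in degree two, and in signature $(2,n-3)$ the Poincar\'e lemma for $\dbar_b$ fails in that degree \cite{AFN}. Compare also \cite{NR}.

We use a formula in which no equation of degree two is solved. Our main result is the following.

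\begin{thm}\label{main}
Let $M$ be a $C^\infty$ CR manifold of hypersurface type. If the Levi form at a point has at least two positive and at least two negative eigenvalues, then $M$ is locally embeddable at that point.
\end{thm}

The remaining eigenvalues are arbitrary and may vanish. Together with \cite{Ku,Ak,JT}, the theorem settles the Levi nondegenerate case in every dimension $2n-1\ge7$.

\begin{cor}\label{sig}
Let $n\ge4$ and $n_++n_-=n-1$. All $C^\infty$ CR manifolds of hypersurface type with Levi signature $(n_+,n_-)$ are locally embeddable if and only if $\min(n_+,n_-)\ne1$.
\end{cor}

\begin{cor}\label{nn}
Let $M$ and the point be as in Theorem \ref{main}.

(i) If $M$ is the boundary of a manifold with an integrable almost complex structure that is smooth up to $M$, then near the point there are holomorphic coordinates that are smooth up to $M$.

(ii) Every smooth CR vector bundle over $M$ has a CR frame near the point.
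\end{cor}

The definite case in dimension five and CR manifolds of higher codimension are not discussed here.

The proof has three parts. First, on a thin collar of a model quadric we prove an estimate in degree one with weight $e^{-\tau\psi}$ and constants polynomial in $\tau$. It depends on the model having two \emph{equal} eigenvalues of each sign. A curved hypersurface need not have this property, but after scaling it fits inside the collar. Second, we run Webster's iteration \cite{W1} while increasing $\tau$ slowly. As in Carleman's method, the weight suppresses the errors made by cutting off. This yields approximately holomorphic coordinates on the collar. Third, we use these coordinates to turn an $\ve$-integrable collar of $M$ of thickness $h$ into an $\ve^{9/10}$-integrable collar of thickness $h^{5/6}$. Since $9/10>5/6$, a formal extension of the CR structure improves to an exact one. The plan of embedding $M$ by extending its structure to a collar is due to Catlin \cite{Ca}.

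Section 2 contains the weighted homotopy formula and its consequences for functions. The iteration is carried out in Section 3. In Section 4 we thicken the collar and prove the results above.

\section{Weighted homotopy formula for a collar}

For $U\subset\C^n$ we let $\|f\|_{k;U}$ be the infimum of the $C^{k,1/2}(\C^n)$ norms of all extensions of $f|_U$. We omit $U$ when $U=\C^n$. These norms obey the usual estimates for products, and for composition with diffeomorphisms of $\C^n$ that are $C^{2,1/2}$-close to the identity ($k\le2$). Unless stated otherwise, $C$ depends only on $n$.

Let $n\ge5$, and write $\zeta=(z,w)\in\C^{n-1}\times\C$ with $w=x+iy$. Put $e_1=e_2=1$, $e_3=e_4=-1$, and $e_j=0$ for $4<j<n$. For $0<d\le1/10$ and $0<s\le1/10$ define
\[
 \rho=y-\sum_{j<n}e_j|z_j|^2,\qquad \psi=|z|^2+d^{-2}\rho^2+\RE w^2,\qquad
 \Om_s=\{|z|<\tfrac12,\ \psi<s\}.
\]
If $|z|\le1/2$ then $y^2\le2\rho^2+|z|^2/2$, and therefore
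\begin{equation}\label{psi}
 \tfrac12\left(|z|^2+x^2+d^{-2}\rho^2\right)\le\psi\le|z|^2+x^2+d^{-2}\rho^2 .
\end{equation}
So $\Om_s$ is a collar of a piece of the quadric $\{\rho=0\}$, of width about $\sqrt s$ and thickness about $d\sqrt s$. It lies in the unit ball and in $\{|x|<1/2,\ |\rho|<d/2\}$. On $\Om_{1/10}$ we have $|\nabla\psi|\le C/d$, and all higher derivatives of $\psi$ are $O(d^{-2})$. We take cutoff functions to be functions of $\psi$. Cutting off between the levels $t$ and $t+1/(20\tau)$ gives
\begin{equation}\label{exp}
 \|e^{\lambda\psi}\|_{2;\Om_t}\le(\tau/d)^C\sup_{\Om_t}e^{\lambda\psi},\qquad t\le1/20,\quad \tau\ge1,\quad |\lambda|\le\tau .
\end{equation}

We start with an estimate on $X=\C^{n-1}\times(\C/2\pi\mathbb Z)$. Its proof is a weighted form of the Fourier analysis of $\Box_b$ on the Heisenberg group; compare \cite{FS}. In the coordinates $(z,x,\rho)$ let
\[
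 Z_j=\pa_{\bar z_j}-ie_jz_j\pa_x\quad(j<n),\qquad Z_n=\pa_x+i\pa_\rho .
\]
These vector fields commute and annihilate $z$ and $w$. Hence they form a frame of $T^{0,1}X$ whose dual coframe is $\dbar$-closed. We measure forms by declaring this frame orthonormal, and we integrate against $e^{-\phi}$ times Lebesgue measure.

\begin{lemma}\label{basic}
Let $\phi=m|z|^2+\kappa\rho^2$, where $m$ is a positive odd integer and $\kappa\ge1$. Every $(0,1)$ form $\alpha\in\operatorname{Dom}\dbar\cap\operatorname{Dom}\dbar^*$ on $X$ satisfies
\[
 \|\alpha\|^2\le\|\dbar\alpha\|^2+\|\dbar^*\alpha\|^2 .
\]
\end{lemma}

\begin{proof}
There are cutoff functions of $(|z|,\rho)$ that exhaust $X$ and whose $Z_j$-derivatives tend to $0$ uniformly. With Friedrichs' lemma, this reduces the proof to smooth $\alpha$ of compact support. The adjoints of the $Z_j$ are
\[
 Z_j^*=-\pa_{z_j}-ie_j\bar z_j\pa_x+m\bar z_j\quad(j<n),\qquad Z_n^*=-\pa_x+i\pa_\rho-2i\kappa\rho .
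\]
Thus $[Z_j,Z_k^*]=0$ for $j\ne k$, while $[Z_j,Z_j^*]=m-2ie_j\pa_x$ for $j<n$ and $[Z_n,Z_n^*]=2\kappa$. Let $\alpha_j$ be the coefficients of $\alpha$. The mixed terms cancel after an integration by parts, and we obtain
\begin{equation}\label{bk}
 \|\dbar\alpha\|^2+\|\dbar^*\alpha\|^2=\sum_j\Big(\|Z_j^*\alpha_j\|^2+\sum_{k\ne j}\|Z_k\alpha_j\|^2\Big).
\end{equation}
All the operators commute with translations in $x$. We may therefore assume that $\alpha$ depends on $x$ through a factor $e^{itx}$ with $t\in\mathbb Z$. For functions $v$ of this form,
\[
 \|Z_j^*v\|^2-\|Z_jv\|^2=\lambda_j\|v\|^2,\qquad \lambda_j=m+2e_jt\quad(j<n),\qquad\lambda_n=2\kappa .
\]
For $j<n$ the number $\lambda_j$ is an odd integer, so $|\lambda_j|\ge1$ for every $j$.

If $\lambda_j>0$, then $\|Z_j^*\alpha_j\|\ge\|\alpha_j\|$. If $\lambda_j<0$, then $j\le4$, and there is $k\ne j$ with $e_k=e_j$. Then $\lambda_k=\lambda_j\le-1$, so $\|Z_k\alpha_j\|\ge\|\alpha_j\|$. In both cases the $j$-th term of \eqref{bk} is at least $\|\alpha_j\|^2$.
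\end{proof}

\begin{prop}\label{hf}
Let $\tau\ge1$.

(i) Let $\var$ be a $(0,1)$ form of class $C^{1,1/2}$ with compact support in $\Om_{1/10}$. On $\Om_{1/10}$ we can write
\begin{equation}\label{homotopy}
 \var=\dbar H_\tau\var+Q_\tau\var,
\end{equation}
where
\begin{align*}
 \|e^{-\tau\psi}H_\tau\var\|_{2;\Om_{1/20}}&\le(\tau/d)^C\|e^{-\tau\psi}\var\|_1,\\
 \|e^{-\tau\psi}Q_\tau\var\|_{1;\Om_{1/20}}&\le(\tau/d)^C\|e^{-\tau\psi}\dbar\var\|_0 .
\end{align*}

(ii) For every $g\in C^1_c(\Om_{1/10})$ there is an entire function $G$ such that
\[
 \|e^{-\tau\psi}(g-G)\|_{L^2(\Om_{1/10})}\le C\|e^{-\tau\psi}\dbar g\|_{L^2}.
\]
\end{prop}

\begin{proof}
Use Lemma \ref{basic} with an odd $m$ satisfying $|m-2\tau|\le1$, and with $\kappa=2\tau d^{-2}$. On $\Om_{1/10}$ the weights $|e^{-\tau w^2}|^2e^{-\phi}$ and $e^{-2\tau\psi}$ are comparable, and so are the two ways of measuring forms.

(i) Regard $\tilde\var=e^{-\tau w^2}\var$ as a form on $X$. Let $\tilde v$ be its component orthogonal to $\ker\dbar$. Then $\dbar^*\tilde v=0$ and $\dbar\tilde v=\dbar\tilde\var$, so Lemma \ref{basic} gives $\|\tilde v\|\le\|\dbar\tilde\var\|$. By Lemma \ref{basic} and H\"ormander's duality argument \cite[\S4.1]{Ho}, we have $\tilde\var-\tilde v=\dbar\tilde u$ with $\|\tilde u\|\le\|\tilde\var\|$. Set $H_\tau\var=e^{\tau w^2}\tilde u$ and $Q_\tau\var=e^{\tau w^2}\tilde v$. Then \eqref{homotopy} holds, and in $L^2(\Om_{1/10})$ we have
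\begin{equation}\label{l2}
 \|e^{-\tau\psi}H_\tau\var\|\le C\|e^{-\tau\psi}\var\|,\qquad
 \|e^{-\tau\psi}Q_\tau\var\|\le C\|e^{-\tau\psi}\dbar\var\| .
\end{equation}

The two equations for $\tilde v$ show that $v=e^{-\tau\psi}Q_\tau\var$ solves a system
\[
 \mathcal Dv+bv=(e^{-\tau\psi}\dbar\var,\,0).
\]
Here $\mathcal D$ is a fixed first order operator with smooth coefficients and injective symbol, and $b$ has $C^1$ norm at most $(\tau/d)^C$. Apply the interior Schauder estimate on balls of radius $(d/\tau)^C$, after dilating them to unit size. With \eqref{l2}, this bounds $v$ in $C^{1,1/2}$ on $\Om_{1/12}$ by $(\tau/d)^C\|e^{-\tau\psi}\dbar\var\|_0$. The same argument for the elliptic system $\dbar H_\tau\var=\var-Q_\tau\var$ bounds $e^{-\tau\psi}H_\tau\var$ in $C^{2,1/2}$ on $\Om_{1/16}$. A cutoff gives the stated estimates.

(ii) Take $\var=\dbar g$ in the $L^2$ construction. Then $\tilde v=0$, so $e^{-\tau w^2}g-\tilde u$ is holomorphic on $X$. Lift it to $\C^n$ and multiply by $e^{\tau w^2}$ to obtain $G$.
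\end{proof}

We will need two facts about functions. The second is proved with Lewy's analytic discs.

\begin{lemma}\label{runge}
Let $0<\theta<1$ and $0<s\le1/20$. There are $t\in(0,s/4]$, $b\in(0,1/2)$ and $C'$, independent of $d$, with the following properties.

(i) If $g\in C^1(\Om_s)$, $|g|\le2$ and $|\dbar g|\le\ve\le1/3$, then there is an entire function $G$ with $|g-G|\le C'd^{-n-1}\ve^\theta$ on $\Om_t$.

(ii) If $G$ is holomorphic in the unit ball, then $\sup_{|\zeta|<b}|G|\le\sup_{\Om_s}|G|$.
\end{lemma}

\begin{proof}
(i) Let $t=(1-\theta)s/4$, and define $\tau$ by $e^{-\tau s/2}=\ve$. Let $\chi$ be a cutoff supported in $\Om_s$ and equal to $1$ on $\Om_{s/2}$. Then $|e^{-\tau\psi}\dbar(\chi g)|\le C'\ve/d$. Proposition \ref{hf}(ii) gives an entire $G$ with
\[
 \|g-G\|_{L^2(\Om_{2t})}\le C'e^{2t\tau}\ve/d=C'\ve^\theta/d .
\]
Each point of $\Om_t$ is the center of a ball in $\Om_{2t}$ of radius $d/C'$. On that ball $|\dbar(g-G)|\le\ve$. The interior estimate for $\dbar$ proves (i).

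(ii) Suppose $|\zeta|<b$ and $\rho(\zeta)>0$. The disc
\[
 \{(\lambda,z_2,\dots,z_{n-1},w):|\lambda|^2\le|z_1|^2+\rho(\zeta)\}
\]
contains $\zeta$, has its boundary in $\{\rho=0\}$, and lies within $C\sqrt b$ of the origin. By \eqref{psi}, its boundary is in $\Om_s$ if $b$ is small. Now use the maximum principle. If $\rho(\zeta)<0$, vary $z_3$ instead of $z_1$. If $\rho(\zeta)=0$, then $\zeta\in\Om_s$.
\end{proof}

\section{Estimates for coordinates on a collar}

A small $n\times n$ matrix function $A=(a_{jk})$ defines an almost complex structure, with $(0,1)$ vector fields
\[
 X_j=\pa_{\bar\zeta_j}+\sum_ka_{jk}\pa_{\zeta_k},\qquad 1\le j\le n .
\]
Write $\dbar_Af=(X_jf)_j$. The Nijenhuis tensor $N_A$ consists of the coefficients $X_ia_{jk}-X_ja_{ik}$ of the brackets $[X_i,X_j]$. If we view $A$ as a vector-valued $(0,1)$ form, then
\begin{equation}\label{nij}
 \dbar A=N_A+[A,\pa A],
\end{equation}
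where $[A,\pa A]$ denotes a bilinear expression with constant coefficients. The push-forward of the structure by a $C^2$ diffeomorphism $F$ is given by
\begin{equation}\label{push}
 (F_*A)\circ F=(\dbar_A\overline F)^{-1}\,\dbar_AF .
\end{equation}
Since $N_A$ is a tensor, $N_{F_*A}\circ F$ is linear in $N_A$, with coefficients that are smooth functions of $A$ and $dF$.

The important feature of the next theorem is that $\theta$ may be close to $1$ and $\eta$ does not depend on $d$.

\begin{thm}\label{kam}
For each $\theta\in(0,1)$ there exist $\eta\in(0,1/80)$ and $\nu>0$, depending only on $n$ and $\theta$, with the following property. Suppose that $0<\ve\le\delta\le d^\nu$ and
\[
 \|A\|_{1;\Om_{1/20}}\le\delta,\qquad\|N_A\|_{0;\Om_{1/20}}\le\ve .
\]
Then there is a diffeomorphism $F$ of $\C^n$ such that
\[
 \|F-\id\|_2\le\delta^\theta,\qquad\|\dbar_AF\|_{1;\Om_\eta}\le\ve^\theta .
\]
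\end{thm}

\begin{proof}
Put $s_*=1/20$, and choose $\eta$ so that
\begin{equation}\label{eta}
 s_*-3\eta\ge\theta(s_*+\eta).
\end{equation}
Let $j_0$ be a large integer depending only on $n$ and $\theta$. Put $\nu=j_0^2s_*+12j_0$, and define $\ell$ by $\delta=e^{-\nu\ell}$. Then $\ell\ge\log(1/d)>1$. For $j\ge j_0$ let
\[
 \tau_j=j^2\ell,\qquad E_j=6j\ell,\qquad\sigma_j=j^{-3/2},\qquad s_{j_0}=s_*,\qquad s_{j+1}=s_j-2\sigma_j .
\]
For large $j_0$, every $s_j$ exceeds $s_*-\eta$. At step $j$ we write $P$ for any factor bounded by a fixed power of $\tau_{j+1}/(d\sigma_j)$. Such a factor is at most $j^Ce^{C\ell}$. So for large $j_0$, independently of $\ell$ and $d$,
\begin{equation}\label{P}
 P\le e^{\sqrt j\,\ell/2}.
\end{equation}

We construct diffeomorphisms $F_j$ of $\C^n$ with $\|F_j-\id\|_2\le e^{-2j\ell}$. Put $F^j=F_{j-1}\circ\dots\circ F_{j_0}$ and $A_j=(F^j)_*A$, with $F^{j_0}=\id$. We require that $(F^j)^{-1}(\Om_{s_j})\subset\Om_{s_*}$ and
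\begin{equation}\label{ind}
 \|e^{\tau_j(s_j-\psi)}A_j\|_{1;\Om_{s_j}}\le e^{-E_j}.
\end{equation}
For $j=j_0$, \eqref{exp} bounds the left side by $Pe^{\tau_{j_0}s_*}\delta=Pe^{-2E_{j_0}}$, so \eqref{ind} holds. The maps $F^j$ and their inverses stay within $Ce^{-2j_0\ell}$ of the identity in $C^{2,1/2}$. Hence $\|N_{A_j}\|_{0;\Om_{s_j}}\le C\ve$ for all $j$.

\smallskip
\noindent\emph{The inductive step.} Assume \eqref{ind}, and assume also that
\begin{equation}\label{go}
 \ve\le e^{-\tau_{j+1}s_j-E_j}.
\end{equation}
Write $\tau,s,E,\sigma$ for the quantities with index $j$, and $\tau',s'$ for those with index $j+1$. Put $\Delta=\tau'-\tau$, so that $\Delta\le E/2$ and $\Delta\le\tau$. We abbreviate
\[
 |f|_k=\|e^{\tau'(s-\psi)}f\|_{k;\Om_s}.
\]
Let $\chi$ be a cutoff supported in $\Om_s$ and equal to $1$ on $\Om_{s-\sigma}$, and put $\var=\chi A_j$. By \eqref{nij},
\[
 \dbar\var=\dbar\chi\wedge A_j+\chi[A_j,\pa A_j]+\chi N_{A_j}.
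\]
On the support of $\dbar\chi$ we have $s-\psi\le\sigma$. In the quadratic term we use $\tau'\le2\tau$. Thus \eqref{exp}, \eqref{ind} and \eqref{go} give
\[
 |\var|_1\le Pe^{\Delta-E},\qquad
 |\dbar\var|_0\le P\big(e^{\Delta\sigma-E}+e^{-2E}+\ve e^{\tau's}\big)\le Pe^{\Delta\sigma-E}.
\]
Because of the factor $\chi$, these bounds also hold for the corresponding norms on $\C^n$. Apply Proposition \ref{hf}(i) to each component of $\var$. With $u_j=H_{\tau'}\var$ and $v=Q_{\tau'}\var$ we get
\begin{equation}\label{uv}
 |u_j|_2\le Pe^{\Delta-E}\le Pe^{-3j\ell},\qquad|v|_1\le Pe^{\Delta\sigma-E}.
\end{equation}
By \eqref{exp} and \eqref{P}, $u_j|_{\Om_s}$ has an extension to $\C^n$ of $C^{2,1/2}$ norm at most $e^{-2j\ell}$. Let $F_j$ be the identity minus this extension. On $\Om_{s-\sigma}$ we have $A_j=\dbar u_j+v$, so
\[
 \dbar_{A_j}F_j=v-A_j\pa u_j .
\]
Moreover $|A_j\pa u_j|_1\le Pe^{-E}e^{\Delta-E}\le Pe^{-E}$. It follows that
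\begin{equation}\label{new}
 \|e^{\tau'(s-\psi)}\dbar_{A_j}F_j\|_{1;\Om_{s-\sigma}}\le Pe^{\Delta\sigma-E}.
\end{equation}
Since $Pe^{-2j\ell}\le1$, we have
\[
 F_j^{-1}(\Om_{s'})\subset\Om_{s-\sigma},\qquad\tau'\|\psi\circ F_j^{-1}-\psi\|_{1;\Om_{s'}}\le1 .
\]
Now use \eqref{push} and \eqref{new}. Replacing $s$ by $s'=s-2\sigma$ in the weight gains a factor $e^{-2\tau'\sigma}$. Therefore
\[
 \|e^{\tau'(s'-\psi)}A_{j+1}\|_{1;\Om_{s'}}\le Pe^{\Delta\sigma-E-2\tau'\sigma}\le Pe^{-E-\sqrt j\,\ell}\le e^{-E-6\ell}.
\]
This is \eqref{ind} for $j+1$.

\smallskip
\noindent\emph{End of the iteration.} Let $J\ge j_0$ be the first index for which \eqref{go} fails. It exists because $\ve>0$. For large $j_0$,
\[
 \log(1/\ve)<\tau_{J+1}s_*+E_J\le\tau_J(s_*+\eta),\qquad\log(1/\delta)\le\tau_{j_0}(s_*+\eta).
\]
On $\Om_{2\eta}$ we have $s_j-\psi\ge s_*-3\eta$. So \eqref{exp}, \eqref{eta}, \eqref{ind} and \eqref{uv} give
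\[
 \|A_J\|_{1;\Om_{2\eta}}\le e^{-J\ell}\ve^\theta,\qquad\|u_j\|_{2;\Om_{2\eta}}\le e^{-2j\ell}\delta^\theta\quad(j_0\le j<J).
\]
Each $F^j$ moves points by at most $Ce^{-2j_0\ell}\le Cd^{2j_0}$, so it maps $\Om_\eta$ into $\Om_{2\eta}$. On $\Om_\eta$ we have $F^{j+1}-F^j=-u_j\circ F^j$. Summing over $j$ gives $\|F^J-\id\|_{2;\Om_\eta}<\delta^\theta$. By \eqref{push}, $\dbar_AF^J=(\dbar_A\overline{F^J})(A_J\circ F^J)$, and hence $\|\dbar_AF^J\|_{1;\Om_\eta}\le\ve^\theta$. Let $F$ be an extension of $F^J|_{\Om_\eta}$ with $\|F-\id\|_2\le\delta^\theta$.
\end{proof}

\section{Estimates for the thickened collar}

Let $M$ and the point be as in Theorem \ref{main}; in particular $n\ge5$. We begin with a standard formal construction. Put $z^\flat=(z_5,\dots,z_{n-1})$.

\begin{lemma}\label{formal}
Let $\mu\ge3$ be an integer. Near the given point, $M$ can be identified with a neighborhood of $0$ in $\{\xi\in\C^n:\IM\xi_n=0\}$ so that the following hold for some $R_0>0$.

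(i) There is a smooth small matrix function $A_0$ on $\{|\xi|<2R_0\}$ that induces the given CR structure on $M$ and satisfies $N_{A_0}=O(|\IM\xi_n|^\mu)$.

(ii) There are diffeomorphisms $T_p$ of $\{|\xi|<2R_0\}$ into $\C^n$, depending smoothly on $p\in M$, $|p|\le R_0$, such that $T_p(p)=0$, $(T_p)_*A_0=O(|\zeta|^\mu)$, and
\begin{equation}\label{normal}
 (\IM\xi_n)\circ T_p^{-1}=\rho+O\big(|\zeta|^3+|w||\zeta|+|z^\flat||\zeta|\big).
\end{equation}
\end{lemma}

\begin{proof}
(i) In suitable coordinates $(\xi_1,\dots,\xi_{n-1},t)\in\C^{n-1}\times\R$, the bundle $T^{0,1}M$ has a frame
\[
 L_j=\pa_{\bar\xi_j}+\sum_{k<n}c_{jk}\pa_{\xi_k}+c_{jn}\pa_t,\qquad c_{jk}(0)=0,\quad j<n .
\]
The brackets $[L_i,L_j]$ contain no $\pa_{\bar\xi}$ terms, so involutivity forces them to vanish. Write $\xi_n=t+it'$ and define the entries of $A_0$ by
\[
 a_{jk}=\sum_{l=0}^\mu\frac{(it')^l}{l!}\,\pa_t^lc_{jk}\quad(j<n),\qquad a_{nk}=0 .
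\]
On $M$ we have $L_j=X_j+c_{jn}X_n$, so $A_0$ induces the given structure. Also $\pa_{\bar\xi_n}a_{jk}=O(|t'|^\mu)$, which handles the brackets $[X_n,X_j]$. For $i,j<n$, the coefficients of $[X_i,X_j]$ vanish on $M$, and their $\bar\xi_n$-derivatives are $O(|t'|^{\mu-1})$. So these coefficients are $O(|t'|^\mu)$.

(ii) After a real affine change of coordinates, $p=0$ and the matrix $A$ of the structure vanishes at $0$. Suppose that $A=O(|\zeta|^l)$ with $1\le l<\mu$. By \eqref{nij}, $\dbar A=O(|\zeta|^l)$. Hence the Taylor part of $A$ of degree $l$ is $\dbar$-closed. It equals $\dbar u$ for a homogeneous polynomial $u$ of degree $l+1$, which may be chosen to depend linearly on it. By \eqref{push}, the change of coordinates $\zeta-u$ makes $A=O(|\zeta|^{l+1})$. We repeat this until $l=\mu$.

A holomorphic quadratic change of coordinates now puts $\IM\xi_n$ in the form
\[
 \IM w-H_p(z)+O(|\zeta|^3+|w||\zeta|),
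\]
where $H_p$ is a nonzero real multiple of the Levi form at $p$. By hypothesis, a linear change in $z$ makes the restriction of $H_p$ to $\{z^\flat=0\}$ equal to $\sum e_j|z_j|^2$. All these choices can be made smoothly in $p$ near $0$.
\end{proof}

Let $\beta$ be a large integer to be chosen, and apply Lemma \ref{formal} with $\mu=3\beta+10$. We keep the frame $L_j$ from its proof. Put
\[
 V(h,R)=\{\xi:|\xi|<R,\ |\IM\xi_n|<h\}.
\]

\begin{defn}
Let $R\le R_0$ and $0<\ve\le h^\beta$. An \emph{$(h,R,\ve)$-collar} consists of a smooth matrix function $A$ on $V(h,R)$ and a $C^1$ map $\iota:M\cap\{|\xi|<R-h\}\to V(h,R)$ such that
\begin{gather}
 \|A-A_0\|_{C^2}\le h^\beta,\qquad\|\iota-\id\|_{C^1}\le h^\beta,\label{c1}\\
 \|N_A\|_{C^1}\le\ve,\qquad\Big|L_j\iota_k-\sum_la_{lk}(\iota)\,L_j\overline{\iota_l}\Big|\le\ve\quad\text{for all }j,k.\label{c2}
\end{gather}
\end{defn}

The last quantity measures the distance of $\iota_*L_j$ from the $(0,1)$ space of $A$. We call it the \emph{CR defect} of $\iota$ with respect to $A$.

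\begin{prop}\label{thick}
There are $\beta$ and $h_*>0$ with the following property. Suppose that $h\le h_*$, that $R\ge R_0/2$, and that an $(h,R,\ve)$-collar exists. Put $h'=h^{5/6}$.

(i) There is a $C^1$ map $f:M\cap\{|\xi|<h'\}\to\C^n$ with $\|f-T_0\|_{C^1}\le h$ and $|L_jf|\le\ve^{9/10}$.

(ii) There is an $(h',\,R-h^{1/5},\,\ve^{9/10})$-collar.
\end{prop}

\begin{proof}
Fix $\theta=0.99$, and let $\eta$ and $\nu$ be given by Theorem \ref{kam}. We write $O_*(a)$ for a quantity bounded by $h^{-C}a$ when $h$ is small, where $C$ depends only on $n$. How small $h$ must be may depend on $M$ and $\beta$, but not on $R$, $\ve$ or the collar. The symbol $o(1)$ refers to $h\to0$, with the same uniformity. Put
\[
 \ve_1=\ve^{0.95},\qquad\delta_1=h^{0.95\beta}.
\]
Since $\ve\le h^\beta$, we can take $\beta$ so large that each of the finitely many bounds $O_*(\ve_1)$ below is at most $\ve^{9/10}$, and each $O_*(\delta_1)$ is at most $h^{0.9\beta}\le(h')^\beta$.

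\smallskip
\noindent\emph{Step 1: Charts on the old collar.} Put $r=h^{2/5}$ and $d=h^{1/5}$. Then
\[
 r^2d=h,\qquad r=o(d),\qquad h'=o(r^2).
\]
For $p\in M$ with $|p|<R-d/2$, define
\[
 S_p=\Lambda\circ T_p,\qquad\Lambda(z,w)=\big(z_1/r,\dots,z_4/r,\ z^\flat/r^2,\ w/r^2\big).
\]
By \eqref{normal}, on bounded sets we have
\begin{equation}\label{height}
 r^{-2}(\IM\xi_n)\circ S_p^{-1}=\rho+O(r).
\end{equation}
Hence $S_p^{-1}(\Om_{1/10})\subset V(h,R)$.

By the choice of $\mu$, the matrix $(S_p)_*A_0$ is $O_*(h^\beta)$ in $C^5$ on bounded sets. So on $\Om_{1/10}$, \eqref{c1} and \eqref{c2} show that $(S_p)_*A$ is $O_*(h^\beta)$ in $C^2$, and its Nijenhuis tensor is $O_*(\ve)$ in $C^1$. After a cutoff, Theorem \ref{kam} applies if $\beta$ is large. We obtain diffeomorphisms $F_p$ such that
\begin{equation}\label{Fp}
 \|F_p-\id\|_2=O_*(h^{\theta\beta}),\qquad
 \dbar_A(F_p\circ S_p)=O_*(\ve^\theta)\quad\text{on }S_p^{-1}(\Om_\eta).
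\end{equation}
Put $\Phi_p=S_p^{-1}\circ F_p\circ S_p$. If $\xi\in M$ and $|\xi-p|<4h'$, then \eqref{c1} and \eqref{height} give
\begin{equation}\label{center}
 \psi\big(S_p(\iota(\xi))\big)=o(1),\qquad\psi\big(F_p(S_p(\iota(\xi)))\big)=o(1).
\end{equation}
At these points \eqref{c2} and \eqref{Fp} therefore yield
\begin{equation}\label{appcr}
 L_j(S_p\circ\Phi_p\circ\iota)=O_*(\ve_1),\qquad\Phi_p\circ\iota=\id+O_*(\delta_1)\ \text{ in }C^1 .
\end{equation}
The map $f=T_0\circ\Phi_0\circ\iota$ proves (i).

\smallskip
\noindent\emph{Step 2: Holomorphic transition maps.} Call $p$ and $q$ \emph{neighbors} if $|p-q|\le20h'$. For neighbors, $T_pT_q^{-1}=\id+O(h')$ with all derivatives. Since $h'=o(r^2)$, it follows that $S_pS_q^{-1}=\id+o(1)$ on bounded sets, again with all derivatives. By \eqref{height}, $\rho\circ S_pS_q^{-1}=\rho+o(d)$. Hence $\psi\circ S_pS_q^{-1}=\psi+o(1)$ on $\Om_{1/10}$. By \eqref{Fp}, the map
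\[
 g_{pq}=F_p\circ S_pS_q^{-1}\circ F_q^{-1}
\]
then satisfies, on $\Om_{\eta/2}$,
\[
 \psi\circ g_{pq}=\psi+o(1),\qquad g_{pq}=S_pS_q^{-1}+O_*(\delta_1),\qquad\dbar g_{pq}=O_*(\ve^\theta).
\]
We have $\theta^2>0.95$. So Lemma \ref{runge}(i) gives a constant $\eta_1\le\eta/8$ and entire maps $G_{pq}$ with
\begin{equation}\label{Gg}
 G_{pq}=g_{pq}+O_*(\ve_1)\quad\text{on }\Om_{\eta_1}.
\end{equation}
By Lemma \ref{runge}(ii), the $G_{pq}$ are uniformly bounded on a fixed ball $\{|\zeta|<b_1\}$.

We claim that on a fixed smaller ball about $0$,
\begin{equation}\label{cocycle}
 G_{pq}=S_pS_q^{-1}+O_*(\delta_1),\qquad G_{pq}\circ G_{qv}=G_{pv}+O_*(\ve_1)\qquad\text{in }C^3,
\end{equation}
whenever $p,q,v$ are pairwise neighbors.

For the first estimate, note that $\dbar(S_pS_q^{-1})=O_*(h^\beta)$ in $C^4$ on $\{|\zeta|<2\}$, because $(S_p)_*A_0$ and $(S_q)_*A_0$ satisfy this bound. Solving $\dbar$ on a ball, we find a holomorphic map $G^0_{pq}$ on the unit ball that differs from $S_pS_q^{-1}$ by $O_*(h^\beta)$ in $C^3$. The holomorphic map $G_{pq}-G^0_{pq}$ is $O_*(\delta_1)$ on $\Om_{\eta_1}$. Now apply Lemma \ref{runge}(ii) and Cauchy's estimates.

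For the second estimate, fix $\eta_2\le\eta_1/2$ with $\Om_{2\eta_2}\subset\{|\zeta|<b_1/4\}$. Then $g_{qv}$ maps $\Om_{\eta_2}$ into $\Om_{2\eta_2}$, and $G_{pq}$ is uniformly Lipschitz on $\{|\zeta|<b_1/2\}$. Since $g_{pq}\circ g_{qv}=g_{pv}$, \eqref{Gg} shows that the entire map $G_{pq}\circ G_{qv}-G_{pv}$ is $O_*(\ve_1)$ on $\Om_{\eta_2}$. Lemma \ref{runge}(ii) and Cauchy's estimates finish the proof of \eqref{cocycle}.

Since $h'=o(r^2)$, the image under $S_q$ of the Euclidean ball $B(q,40h')$ lies in the ball where \eqref{cocycle} holds. On $B(q,40h')$ define
\[
 K_{pq}=S_p^{-1}\circ G_{pq}\circ S_q .
\]
The derivatives of $K_{pq}$ up to order five are $O_*(1)$. By \eqref{cocycle},
\begin{equation}\label{K}
 K_{pq}=\id+O_*(\delta_1),\qquad K_{pq}\circ K_{qv}=K_{pv}+O_*(\ve_1)\qquad\text{in }C^3 .
\end{equation}
Let $A_p=(S_p^{-1})_*0$ be the pull-back of the standard complex structure by $S_p$. It is integrable, and $A_p=A_0+O_*(h^\beta)$ in $C^3$ on $B(p,40h')$. Since $G_{pq}$ is holomorphic,
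\begin{equation}\label{Khol}
 (K_{pq})_*A_q=A_p .
\end{equation}

\smallskip
\noindent\emph{Step 3: The new structure.} Put $V'=V(h',R-d)$, and let $W$ be the $h'/2$-neighborhood of $V'$. Choose a maximal $h'$-separated subset $\mathcal P$ of $M\cap\{|\xi|<R-d/2\}$. The balls $B(p,2h')$, $p\in\mathcal P$, cover $W$, and each $p$ has a bounded number of neighbors in $\mathcal P$. Choose functions $\chi_p\ge0$ supported in $B(p,3h')$, with $\sum\chi_p=1$ on $W$ and with derivatives up to order five that are $O_*(1)$.

On $B(q,4h')\cap W$ define
\[
 \Psi_q=\frac{\sum_v(\chi_v\circ K_{vq})\,K_{vq}}{\sum_v\chi_v\circ K_{vq}},
\]
where $v$ runs over the neighbors of $q$ in $\mathcal P$. Only points with $|v-q|<8h'$ contribute. By \eqref{K}, the denominator is $1+O_*(\delta_1)$, and
\begin{equation}\label{Psi}
 \Psi_q=\id+O_*(\delta_1),\qquad\Psi_p\circ K_{pq}=\Psi_q+O_*(\ve_1)\qquad\text{in }C^3,
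\end{equation}
wherever these maps are defined. All the maps here move points by $o(h')$, so the changes in their domains cause no difficulty.

The structure $A_q'=(\Psi_q)_*A_q$ is integrable and is defined on $B(q,\frac72h')\cap V'$. By \eqref{Khol}, $A_p'=(\Psi_p\circ K_{pq})_*A_q$ on overlaps. So \eqref{push} and \eqref{Psi} give
\[
 A_q'=A_0+O_*(\delta_1),\qquad A_p'=A_q'+O_*(\ve_1)\qquad\text{in }C^2 .
\]
Define $A'=\sum_p\chi_pA_p'$ on $V'$. Then $A'=A_0+O_*(\delta_1)$ in $C^2$. On $B(q,\frac72h')\cap V'$ we also have $A'=A_q'+O_*(\ve_1)$ in $C^2$. Since $N_{A_q'}=0$, it follows that $N_{A'}=O_*(\ve_1)$ in $C^1$.

\smallskip
\noindent\emph{Step 4: The new map of $M$.} For $\xi\in M\cap B(p,3h')$ with $|\xi|<R-d-h'$, put
\[
 \iota_p=\Psi_p\circ\Phi_p\circ\iota .
\]
The map $\Psi_p\circ S_p^{-1}$ is holomorphic from the standard structure to $A_p'$. So by \eqref{appcr}, the CR defect of $\iota_p$ with respect to $A_p'$ is $O_*(\ve_1)$. The same then holds with respect to $A'$. Also $\iota_p=\id+O_*(\delta_1)$ in $C^1$.

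On overlaps, \eqref{center} and \eqref{Gg} give $K_{pq}\circ\Phi_q\circ\iota=\Phi_p\circ\iota+O_*(\ve_1)$. With \eqref{Psi}, this shows that $|\iota_p-\iota_q|=O_*(\ve_1)$.

Put $\iota'=\sum_p\chi_p\iota_p$. Then $\iota'=\id+O_*(\delta_1)$ in $C^1$. On the domain of $\iota_q$,
\[
 \iota'=\iota_q+O_*(\ve_1),\qquad
 d\iota'=\sum_p\chi_p\,d\iota_p+\sum_p(\iota_p-\iota_q)\,d\chi_p=\sum_p\chi_p\,d\iota_p+O_*(\ve_1).
\]
The expression in \eqref{c2} is linear in the differential of the map and Lipschitz in its value. Hence $\iota'$ has CR defect $O_*(\ve_1)$ with respect to $A'$. By the choice of $\beta$, the pair $(A',\iota')$ is an $(h',R-d,\ve^{9/10})$-collar.
\end{proof}

We can now prove the results stated in the introduction.

\begin{proof}[Proof of Theorem \ref{main}]
Fix $\beta$ and a small $h_*$ as in Proposition \ref{thick}. For $k\ge0$ put $h_k=h_*^{(6/5)^k}$, so that $h_k^{5/6}=h_{k-1}$. We may assume that $\sum_kh_k^{1/5}\le R_0/2$.

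By Lemma \ref{formal}(i), the pair $(A_0,\id)$ is an $(h_k,R_0,h_k^\beta)$-collar. Apply Proposition \ref{thick}(ii) to it $k$ times. We obtain an $(h_*,R,\ve_{(k)})$-collar with $R\ge R_0/2$ and
\[
 \ve_{(k)}=h_k^{\beta(9/10)^k}=h_*^{\beta(27/25)^k}.
\]
This tends to $0$ as $k\to\infty$.

On the fixed set $M\cap\{|\xi|<h_*^{5/6}\}$, Proposition \ref{thick}(i) now gives maps $f_k$ with $\|f_k-T_0\|_{C^1}\le h_*$ and $L_jf_k\to0$ uniformly. A subsequence converges uniformly to a Lipschitz map $f$. It satisfies $L_jf=0$ in the sense of distributions, and $|d(f-T_0)|\le Ch_*$ almost everywhere on $M$.

We use Kohn's local regularity theorem: where the Levi form has eigenvalues of both signs, that is, under condition $Y(0)$, every locally square integrable CR function is $C^\infty$. See \cite[\S5.4]{FK} or \cite[Chapter 8]{CS}. Thus $f$ is smooth near $0$. The map $T_0|_M$ is an immersion that does not depend on $h_*$. So if $h_*$ was chosen small enough, $f$ is an immersion at $0$. It is therefore an embedding of a neighborhood of $0$ satisfying \eqref{cr}.
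\end{proof}

\begin{proof}[Proof of Corollary \ref{sig}]
If $\min(n_+,n_-)=0$, embeddability is the theorem of Kuranishi and Akahori \cite{Ku,Ak}. If $\min(n_+,n_-)=1$, counterexamples are given in \cite{JT}. The remaining signatures are covered by Theorem \ref{main}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{nn}]
(i) Let $f$ be a local CR embedding of $M$. By the usual formal power series argument, $f$ has a smooth extension $\tilde f$ to the manifold whose $\dbar$ vanishes to infinite order on $M$. Along $M$, the differential $d\tilde f$ is complex linear and has real rank at least $2n-1$, so it is invertible. Thus $\tilde f$ carries the given structure to an integrable structure on one side of $f(M)$ that agrees with the standard one to infinite order on $f(M)$. Extend it by the standard structure to the other side. The result is smooth and integrable on a full neighborhood, and the Newlander--Nirenberg theorem applies.

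(ii) In a local smooth frame, the bundle is given by commuting operators $L_j+\Gamma_j$, where the $\Gamma_j$ are matrices. Let $v$ denote the fiber coordinates. The fields $L_j-(\Gamma_jv)\cdot\pa_v$ and $\pa_{\bar v}$ define a CR structure of hypersurface type on the total space. Its Levi form is the pull-back of that of $M$, so Theorem \ref{main} gives a CR embedding near the zero section over the given point.

Let $g$ be a component of this embedding. Differentiating the equations for $g$ with respect to $v$ at $v=0$ gives $L_j(\pa_vg)=(\pa_vg)\Gamma_j$. So $\pa_vg|_{v=0}$ is a CR section of the dual bundle. These sections span the dual fiber, because the embedding is a holomorphic immersion on each fiber. Choose a frame among them and take the dual frame.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Ak} T. Akahori, \emph{A new approach to the local embedding theorem of CR-structures for $n\ge4$}, Mem. Amer. Math. Soc. \textbf{67} (1987), no. 366.

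\bibitem{AFN} A. Andreotti, G. Fredricks and M. Nacinovich, \emph{On the absence of Poincar\'e lemma in tangential Cauchy--Riemann complexes}, Ann. Scuola Norm. Sup. Pisa (4) \textbf{8} (1981), 365--404.

\bibitem{BH} J. Brinkschulte and C. D. Hill, \emph{Inflexible CR submanifolds}, Math. Z. \textbf{287} (2017), 461--472.

\bibitem{Ca} D. Catlin, \emph{Sufficient conditions for the extension of CR structures}, J. Geom. Anal. \textbf{4} (1994), 467--538.

\bibitem{CS} S.-C. Chen and M.-C. Shaw, \emph{Partial differential equations in several complex variables}, AMS/IP Stud. Adv. Math. 19, 2001.

\bibitem{FK} G. B. Folland and J. J. Kohn, \emph{The Neumann problem for the Cauchy--Riemann complex}, Ann. of Math. Stud. 75, Princeton Univ. Press, 1972.

\bibitem{FS} G. B. Folland and E. M. Stein, \emph{Estimates for the $\dbar_b$ complex and analysis on the Heisenberg group}, Comm. Pure Appl. Math. \textbf{27} (1974), 429--522.

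\bibitem{GG} C. Gan and X. Gong, \emph{Global Newlander--Nirenberg theorem for domains with $C^2$ boundary}, Michigan Math. J. \textbf{74} (2024).

\bibitem{Go} X. Gong, \emph{H\"older estimates for homotopy operators on strictly pseudoconvex domains with $C^2$ boundary}, Math. Ann. \textbf{374} (2019), 841--880.

\bibitem{GS} X. Gong and Z. Shi, \emph{Global Newlander--Nirenberg theorem on domains with finite smooth boundary in complex manifolds}, arXiv preprint, 2024.

\bibitem{GW} X. Gong and S. M. Webster, \emph{Regularity in the local CR embedding problem}, J. Geom. Anal. \textbf{22} (2012), 261--293.

\bibitem{Ho} L. H\"ormander, \emph{An introduction to complex analysis in several variables}, 3rd ed., North-Holland, 1990.

\bibitem{JT} H. Jacobowitz and F. Treves, \emph{Aberrant CR structures}, Hokkaido Math. J. \textbf{12} (1983), 276--292.

\bibitem{Ku} M. Kuranishi, \emph{Strongly pseudoconvex CR structures over small balls, I--III}, Ann. of Math. (2) \textbf{115} (1982), 451--500; \textbf{116} (1982), 1--64 and 249--330.

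\bibitem{NR} A. Nagel and J.-P. Rosay, \emph{Nonexistence of homotopy formula for $(0,1)$ forms on hypersurfaces in $\C^3$}, Duke Math. J. \textbf{58} (1989), 823--827.

\bibitem{Ni} L. Nirenberg, \emph{On a question of Hans Lewy}, Russian Math. Surveys \textbf{29} (1974), 251--262.

\bibitem{Sh} Z. Shi, \emph{Weighted Sobolev $L^p$ estimates for homotopy operators on strictly pseudoconvex domains with $C^2$ boundary}, arXiv:1907.00264.

\bibitem{SY} Z. Shi and L. Yao, \emph{Sobolev $\frac12$ estimates for $\dbar$ equations on strictly pseudoconvex domains with $C^2$ boundary}, arXiv:2107.08913.

\bibitem{W1} S. M. Webster, \emph{A new proof of the Newlander--Nirenberg theorem}, Math. Z. \textbf{201} (1989), 303--316.

\bibitem{W2} S. M. Webster, \emph{On the proof of Kuranishi's embedding theorem}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire \textbf{6} (1989), 183--207.

\end{thebibliography}

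\end{document}
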